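# Chaos in non-potential Burgers turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the Burgers equation on a torus is driven by a random gradient force, solutions with the same mean velocity converge to each other. We show that an arbitrarily small solenoidal component of the force can turn this synchronization into chaos. The force consists of bounded, independent, statistically homogeneous kicks, and its non-potential part has size $\varepsilon$. For large-scale forcing, in every dimension $d\ge2$ and at every viscosity $\nu>0$, the top Lyapunov exponent of the untruncated equation is $(\Lambda+o(1))\varepsilon^2$ with $\Lambda>0$. If the forcing amplitudes have a smooth density, then $\Lambda$ is of exact order $1/\nu$ as $\nu\to0$. The proofs rest on an exact martingale supplied by Galilean invariance and on a winding-number argument for directed polymers.

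## 1 From synchronization to chaos

Since the work of Hopf and Cole, the Burgers equation has been regarded as a hydrodynamical model with no sensitive dependence on initial data. The theory of the randomly forced equation, reviewed by Bec and Khanin [1], supports this view. On a torus, and for a gradient force, there is one stationary solution for each mean velocity, and it attracts all potential solutions with that mean. This "one force, one solution" principle goes back to Sinai [2] and to E, Khanin, Mazel and Sinai [3], and was extended to higher dimensions in [4,5]. For kicked forces, hyperbolicity of the global minimizer and exponential convergence are now known in every dimension [6,7].

All these results require the velocity to be a gradient. Section 8 of [1] lists the non-potential equation among the main open problems. Global well-posedness and a priori estimates have since been obtained for it [8,9], but to our knowledge it has remained unknown whether its solutions synchronize or separate.

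Positive Lyapunov exponents for a velocity field itself, as opposed to the particles it carries, are known in few cases. For the stochastic two-dimensional Navier–Stokes equation they were established for Galerkin truncations in [10]. The recent preprint [11] obtains one without truncation, through shear near an attracting equilibrium perturbed by weak noise.

Here we prove that non-potential Burgers turbulence is chaotic. The state being perturbed is the random potential régime, at an arbitrary Reynolds number.

The rest of this section states the results. Section 2 collects the tools. Section 3 reduces the Lyapunov exponent of the equation to that of a $d\times d$ stochastic differential equation. Section 4 shows that the latter is positive, and Section 5 finds its order of magnitude at small viscosity. Section 6 discusses what remains open.

### 1.1 The model

On $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\ge2$, we consider
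$$\partial_tv+(v\cdot\nabla)v=\nu\nabla^2v+\sum_{n\ge1}\big(f_n(x)+\varepsilon g_n(x)\big)\,\delta(t-n),\qquad f_n=-\nabla F_n .\tag{1.1}$$
Throughout, $(f_n)_{n\in\mathbb Z}$ and $(g_n)_{n\in\mathbb Z}$ are two independent sequences of i.i.d. vector fields. Their laws are invariant under translations and have bounded support in $C^1$, and $g_n$ has zero spatial mean. We say that $g$ is *transverse at* the wavevector $k$ if its Fourier coefficient satisfies
$$\mathbb E\,|a\cdot\hat g_0(k)|^2>0\quad\text{for every real } a\perp k,\ a\neq0 .$$

The initial velocity $v_0$ is any curl-free $C^1$ field, for instance $0$. Let $v_n$ be the velocity just before the $n$th kick, and let $J_n$ be the derivative of the map $v_0\mapsto v_n$ in $C^1$. Put
$$\lambda_-=\liminf_{n\to\infty}\frac1n\log\|J_n\|,\qquad \lambda_+=\limsup_{n\to\infty}\frac1n\log\|J_n\| .$$

### 1.2 Main results

We call the forcing *chaotic* if there are $c,C,\varepsilon_0>0$ such that the following hold for $0<\varepsilon<\varepsilon_0$ and every $v_0$.

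- Almost surely, $c\varepsilon^2\le\lambda_-\le\lambda_+\le C\varepsilon^2$.
- For every constant vector $\beta\ne0$, however small, the solutions issued from $v_0$ and $v_0+\beta$ are almost surely more than $\varepsilon^3$ apart in $C^1$ at some time.

For $\varepsilon=0$, by contrast, these two solutions stay within $C|\beta|$ of each other at all times $n\ge1$ (Lemma 3).

**Theorem 1.** *Let $d\ge2$ and $\nu>0$ be arbitrary. The forcing is chaotic in each of the following cases.*

*(a) Large-scale forcing: $F_n=\sum_jA_{n,j}\cos2\pi(x_j+\vartheta_{n,j})$, no amplitude $A_{n,j}$ is almost surely zero, and $g$ is transverse at the unit vectors $e_1,\dots,e_d$.*

*(b) Separable forcing: $F_n=\sum_jF_{n,j}(x_j)$, no $F_{n,j}$ is almost surely constant, and $g$ is transverse at all nonzero wavevectors on the coordinate axes.*

*(c) The potential in (a) or (b) is replaced by $F_n+\alpha G_n$, with $|\alpha|$ small enough. Here $(-\nabla G_n)$ is any further independent sequence satisfying the assumptions made on $(f_n)$.*

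*(d) Weak forcing: $F_n=\alpha G_n$ with $\alpha\neq0$ small enough, and the wavevectors at which $\mathbb E|\hat G_0(k)|^2>0$ and $g$ is transverse span $\mathbb R^d$.*

*In cases (a) and (b) there is $\Lambda>0$ such that $\lambda_\pm=(\Lambda+o(1))\varepsilon^2$ almost surely. The error is bounded uniformly in $v_0$ and in the realization.*

**Theorem 2.** *In case (a), suppose that each complex amplitude $A_{n,j}e^{2\pi i\vartheta_{n,j}}$ has a $C^1$ density on $\mathbb C$. Then there are $c,C>0$ such that, for all small $\nu$,*
$$c/\nu\le\Lambda\le C/\nu .$$

### 1.3 The mechanism

The following picture is only a guide to the proofs. For $\varepsilon=0$ the mean velocity $b$ is conserved and labels the stationary solutions. A solenoidal kick creates vorticity, and while this vorticity decays it changes $b$ by an amount of order $\varepsilon$. That amount depends on $b$, because $b$ determines how the flow is swept past successive kicks. The mean velocity is therefore carried by a random flow on $\mathbb R^d$.

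For separable forcing, the change of $b_i$ does not depend on $b_i$ at leading order. The random flow is then a superposition of shears, much like the random sine flow used in studies of mixing [12]. It preserves volume, and Furstenberg's theorem makes it chaotic.

## 2 Basic tools

Let $X=C^1(\mathbb T^d;\mathbb R^d)$, with norm $\|\cdot\|$. We write $mv$ for the spatial mean of $v$, and set $P=I-m$ and $\tau_av=v(\cdot-a)$. Let $\mathcal P\subset X$ be the space of curl-free fields and $\mathcal P_0\subset\mathcal P$ that of gradients.

In Sections 2–4 the constants $C$ and $\theta\in(0,1)$ may change from line to line. They depend on $\nu$ and on the laws of the kicks, but not on the time, the mean velocity, $\varepsilon$, $v_0$ or the realization.

### 2.1 The time-one map

Let $S$ be the time-one map of the unforced equation. By the maximum principle and standard parabolic estimates, $S$ is smooth from $X$ to every $C^r$, and each of its derivatives is bounded on bounded sets. It maps $\mathcal P$ to itself and preserves the mean there. Translation and Galilean invariance give
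$$S(b+\tau_av)=b+\tau_{a+b}Sv,\qquad DS(v)\beta=\beta-(\beta\cdot\nabla)Sv\quad(\beta\in\mathbb R^d).\tag{2.1}$$
In particular, the bounds on derivatives of $S$ at $v$ depend only on $\|Pv\|$.

Let $p$ be the periodic heat kernel at time one. If $v=b-2\nu\nabla\log Z$, the Hopf–Cole formula gives $Sv=b-2\nu\nabla\log\tau_b(p*Z)$. Since $p$ is smooth and positive, the set $PS(\mathcal P)$ is bounded in every $C^r$.

### 2.2 The potential régime

Here $\varepsilon=0$, and $(f_n)$ is any sequence in the support of the law. The first lemma is essentially contained in [2], and we give the short proof of the form we need.

**Lemma 3.** *For each $b\in\mathbb R^d$ there is a unique sequence $u_n^b\in\mathcal P$ with mean $b$ and $u^b_{n+1}=S(u^b_n+f_n)$. It depends only on the kicks before time $n$, and all its derivatives in $b$ are bounded. If $v\in\mathcal P_0$, the solution started from $v+b$ just after the kick $n-k$ differs at time $n$ from $u_n^b$ by $O(\theta^k)$, uniformly in $v$. The same holds for its derivatives in $b$.*

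*Proof.* A perturbation $\nabla\phi$ of a potential solution $v$ obeys
$$\partial_t\phi+v\cdot\nabla\phi=\nu\nabla^2\phi .\tag{2.2}$$
After the first step, the drift is bounded in the frame moving with velocity $b$. The time-one kernel of (2.2) is thus bounded above and below [13], and the oscillation of $\phi$ shrinks by a fixed factor at each step. By parabolic smoothing, the linearized dynamics contracts $\mathcal P_0$ exponentially. Integrating along the segment that joins two data with equal means gives existence, uniqueness and convergence.

The $b$-derivatives of the mean-zero part of a solution lie in $\mathcal P_0$. By (2.1) and induction on their order, they solve the linearized recursion with bounded sources in $\mathcal P_0$. They are therefore bounded. Their convergence follows from the interpolation inequality
$$\|\Phi'\|_\infty^2\le C\|\Phi\|_\infty\big(\|\Phi\|_\infty+\|\Phi''\|_\infty\big).\qquad\square\tag{2.3}$$

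Put
$$L_n^b=DS(u_n^b+f_n),\qquad L^b_{n+k,n}=L^b_{n+k-1}\cdots L^b_n,\qquad R_n^b=\partial_bu_n^b:\mathbb R^d\to\mathcal P .$$
We omit the superscript when $b=0$. Then $L_nR_n=R_{n+1}$ and $mR_n=I$. On $\mathcal P$ we have $L_{n+k,n}=R_{n+k}m+O(\theta^k)$.

### 2.3 Response of the mean velocity

We say that *vorticity decays* if, for all sequences of kicks in the support,
$$\operatorname{dist}(L_{n+k,n}y,\mathcal P)\le C\theta^k\|y\|,\qquad y\in X.\tag{V}$$
By (2.1), the same bound then holds for every $b$.

Condition (V) always holds for $d=2$. Indeed, the vorticity of $y$ has zero mean and solves the Fokker–Planck equation $\partial_t\omega+\nabla\cdot(u\omega)=\nu\nabla^2\omega$, so it decays exponentially by the kernel bounds used above. Section 4 verifies (V) for separable forcing in every dimension.

**Lemma 4.** *Assume (V). The limit $\ell^b_n=\lim_{k\to\infty}mL^b_{n+k,n}$ exists. The convergence is exponential, also for the derivatives in $b$, and these derivatives are bounded. Moreover,*
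$$L_{n+k,n}=R_{n+k}\ell_n+O(\theta^k),\qquad\ell_{n+1}L_n=\ell_n,\qquad\ell_n=m\ \text{ on }\mathcal P.\tag{2.4}$$
*Changing the kicks at times more than $k$ away from $n$ changes $\ell_n^b$ and $\partial_b\ell_n^b$ by $O(\theta^k)$.*

*Proof.* Let $\|y\|=1$, and write $L_{n+k,n}y=y_k+O(\theta^k)$ with $y_k\in\mathcal P$. Then $y_{k+1}-L_{n+k}y_k$ lies in $\mathcal P$ and is $O(\theta^k)$. Summing these sources with the estimate known on $\mathcal P$ gives (2.4), and the same argument applies for each $b$.

In particular the products $L^b_{n+k,n}$ are bounded. By the Leibniz rule their $j$th derivatives in $b$ are $O(k^j)$. Applying (2.3) to the difference of consecutive terms of $mL^b_{n+k,n}$ gives exponential convergence of the derivatives.

Finally, by Lemma 3, the distant kicks change each factor of $L^b_{n+k,n}$ by $O(\theta^k)$. This proves the last claim for $\ell_n^b$, and (2.3) proves it for $\partial_b\ell^b_n$. $\square$

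Thus $\varepsilon\ell_n^bg_n$ is, to first order, the eventual change of the mean velocity caused by the kick $\varepsilon g_n$. The central object of the paper is its Jacobian matrix
$$B_n=\partial_b(\ell_n^bg_n)\big|_{b=0},\qquad B=B_0 .\tag{2.5}$$
This random matrix is bounded. It is centered, because $\mathbb Eg_n=0$ by homogeneity.

*Dependence on a parameter.* If the potentials are $F_n+\alpha G_n$, the proof of Lemma 3 applies to derivatives in $(b,\alpha)$. Condition (V) says that all products of some fixed length contract $X/\mathcal P$. If it holds at $\alpha=0$, it therefore holds uniformly for small $\alpha$. The proof of Lemma 4 then shows that $B$ is smooth in $\alpha$, with bounded derivatives.

### 2.4 Brownian products of matrices

Let $W_t$ be a matrix-valued Brownian motion such that $W_1$ has the covariance of $B$. Let $M_t$ solve the Itô equation $dM=dW\,M$, with $M_0=I$. Define
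$$\Lambda_-=\sup_{t>0}\,\min_{|\xi|=1}\frac1t\,\mathbb E\log|M_t\xi|,\qquad\Lambda_+=\inf_{t>0}\,\max_{|\xi|=1}\frac1t\,\mathbb E\log|M_t\xi| .\tag{2.6}$$
By the Markov property, $\min_\xi\mathbb E\log|M_t\xi|$ is superadditive in $t$ and $\max_\xi\mathbb E\log|M_t\xi|$ is subadditive. Hence $\Lambda_-\le\Lambda_+$. Both quantities are homogeneous of degree one in the covariance of $B$. As functions of this covariance, $\Lambda_-$ is lower and $\Lambda_+$ is upper semicontinuous.

**Lemma 5.** *Suppose that $\operatorname{tr}B=0$ almost surely, that $\mathbb E B^2=0$, and that the linear span of the support of $B$ generates the Lie algebra $\mathfrak{sl}_d$. Then $\Lambda_-=\Lambda_+>0$.*

*Proof.* Since $\mathbb EB^2=0$, the Itô and Stratonovich equations for $M$ coincide. Hence $M_t\in \mathrm{SL}_d(\mathbb R)$. By the support theorem [14] and Chow's theorem, the law of $M_1$ has full support in this group.

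For i.i.d. matrices with full support in $\mathrm{SL}_d(\mathbb R)$ and integrable logarithm of the norm, the top exponent is positive [15], and $n^{-1}\mathbb E\log|M_n\xi|$ converges to it uniformly on the unit sphere [16, Part A, Ch. III]. $\square$

## 3 Growth of perturbations

**Proposition 6.** *Assume (V). Then, almost surely and uniformly in $v_0$,*
$$(\Lambda_--o(1))\,\varepsilon^2\le\lambda_-\le\lambda_+\le(\Lambda_++o(1))\,\varepsilon^2 .$$
*If $\Lambda_->0$, the forcing is chaotic.*

The linearized dynamics is perturbed at order $\varepsilon$, while the exponent is of order $\varepsilon^2$. Second-order terms in the dynamics could therefore change its sign. We do not compute them. Instead, Galilean invariance shows that they produce no drift.

### 3.1 The co-moving frame

Let $b_n=mv_n$, $a_1=0$ and $a_{n+1}=a_n+b_n$. Write $v_n=b_n+\tau_{a_n}w_n$. The shift $a_n$ is measurable with respect to the $\sigma$-algebra $\mathcal F_n$ of the kicks before time $n$. By homogeneity, the shifted kicks $\tau_{-a_n}(f_n,g_n)$, $n\ge1$, are again i.i.d. with the original law. We rename them $(f_n,g_n)$, and define $u_n,L_n,R_n,\ell_n$ with these kicks. By (2.1),
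$$w_{n+1}=PS(w_n+f_n+\varepsilon g_n),\qquad b_{n+1}=b_n+mS(w_n+f_n+\varepsilon g_n).\tag{3.1}$$
An infinitesimal perturbation of $v_n$, translated by $-a_n$, evolves by
$$y_{n+1}=K_ny_n,\qquad K_n=DS(w_n+f_n+\varepsilon g_n).\tag{3.2}$$

We first show that products of the operators $PL_n$ decay exponentially on mean-zero fields. Let $mz_0=0$, $\|z_0\|=1$ and
$$z_{k+1}=PL_{n+k}z_k=L_{n+k}z_k-c_k,\qquad c_k=m(L_{n+k}-I)z_k .$$
Modulo $\mathcal P$, the field $z_k$ equals $L_{n+k,n}z_0$. Since $m(L_{n+k}-I)$ vanishes on $\mathcal P$, condition (V) gives $|c_k|\le C\theta^k$. By (2.4),
$$z_k=R_{n+k}\Big(\ell_nz_0-\sum_{j<k}c_j\Big)+O(k\theta^k).$$
Taking the mean shows that the bracket is $O(k\theta^k)$, and hence so is $z_k$.

Next, (3.1) gives
$$w_{n+1}-u_{n+1}=PL_n(w_n-u_n)+O\big(\varepsilon+\|w_n-u_n\|^2\big).$$
The field $w_1$ lies in the bounded set $PS(\mathcal P)$. By Lemma 3, $\|w_{n_0}-u_{n_0}\|\le C\theta^{n_0}+C_{n_0}\varepsilon$. We take $n_0$ large and then $\varepsilon$ small. The contraction just proved keeps $\|w_n-u_n\|$, and hence $\|K_n-L_n\|$, as small as we wish for all $n\ge n_0$. It also provides a non-random time $n_1=n_1(\varepsilon)$ such that
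$$\|w_n-u_n\|+\|K_n-L_n\|\le C\varepsilon\qquad(n\ge n_1).\tag{3.3}$$
Since exponential decay is stable under small perturbations, we have on mean-zero fields
$$\|PK_{n+k-1}\cdots PK_n\|\le C\theta^k\qquad(n\ge n_0).\tag{3.4}$$

### 3.2 The slow directions

For a vector $y$ at time $n$, put $c=|\ell_ny|$ and $r=\|y-R_n\ell_ny\|$. Then $c+r$ is comparable to $\|y\|$. By (2.4) we can fix $k$ such that $k$ steps of (3.2) produce new values $c',r'$ with
$$|c'-c|\le\gamma(c+r),\qquad r'\le r/4+\gamma(c+r).$$
Here $\gamma\le1/10$ for $n\ge n_0$, and $\gamma\le C\varepsilon$ for $n\ge n_1$.

The cone $r\le c$ is therefore invariant. Inside it, $c'\ge0.8\,c$ and $r'/c'\le r/(2c)+3\gamma$. Outside it, $r'\le r/2$.

Consider a constant initial perturbation $\beta\ne0$. By Lemma 3,
$$y_{n_0}=R_{n_0}\beta+O(\theta^{n_0}+C_{n_0}\varepsilon)|\beta|,$$
so $r\le c/2$ at time $n_0$. After increasing $n_1$ we obtain
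$$y_n=R_n\beta_n+O(\varepsilon|\beta_n|),\qquad\beta_n:=my_n\ne0\qquad(n\ge n_1).\tag{3.5}$$

These perturbations control $\|J_n\|$. To see this, let $Y$ be the $d$-dimensional space that they fill at time $n_0$. Let $T=K_{n-1}\cdots K_{n_0}$, where $k$ divides $n-n_0$. By cone invariance, $\ell_nT:Y\to\mathbb R^d$ is bijective. Given $y\in X$, choose $y'\in Y$ with $\ell_nT(y-y')=0$.

No nonzero iterate of $y-y'$ up to time $n$ lies in the cone. At time $n_0$ this gives $\|y'\|\le C\|y\|$, and at later times it gives exponential decay. Hence
$$\max_j\|J_ne_j\|\le\|J_n\|\le C\max_j\|J_ne_j\|+C\theta^n .$$
It thus suffices to find the growth rate of $\beta_n$.

### 3.3 An exact martingale

Let $\eta_n=Py_n$. By (2.1), equation (3.2) reads
$$\beta_{n+1}=\beta_n+mK_n\eta_n,\qquad\eta_{n+1}=PK_n\eta_n-(\beta_n\cdot\nabla)w_{n+1}.\tag{3.6}$$
We add a corrector in the manner of Gordin [17]. For a mean-zero field $z$ and $n\ge n_0$, let
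$$\Gamma_nz=\sum_{k\ge n}\mathbb E\big[mK_k\,(PK_{k-1})\cdots(PK_n)\,z\ \big|\ \mathcal F_n\big].$$
The series converges by (3.4), and
$$\Gamma_nz=\mathbb E\big[mK_nz+\Gamma_{n+1}PK_nz\ \big|\ \mathcal F_n\big].\tag{3.7}$$

The $k$th term of the series is the derivative, at $w_n$ and in the direction $z$, of the function
$$w\mapsto\mathbb E[\,b_{k+1}-b_k\mid w_n=w\,]$$
defined by the Markov chain (3.1). Because the kicks are homogeneous, this function is invariant under translations of $w$. Therefore
$$\Gamma_n\big((\beta\cdot\nabla)w_n\big)=0\qquad\text{for all }\beta\in\mathbb R^d.\tag{3.8}$$
Equations (3.6)–(3.8) show that
$$\xi_n=\beta_n+\Gamma_n\eta_n$$
is a martingale, with no error term.

The corrector is small. If every $K$ is replaced by $L$, each term of the series vanishes on $\mathcal P_0$. By (3.3) and (3.4), $\Gamma_n$ is thus $O(\varepsilon)$ on $\mathcal P_0$ for $n\ge n_1$. Since $PR_n\beta_n\in\mathcal P_0$, (3.5) gives
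$$\xi_n=\beta_n+O(\varepsilon|\beta_n|)\qquad(n\ge n_1).\tag{3.9}$$

### 3.4 Increments over a block

Fix a block length $N$ and a time $n\ge n_1$. Constants that depend on $N$ carry a subscript, and $\varepsilon$ is taken small depending on $N$.

During the block we use the frame that moves with the constant velocity $b_n$. The kicks from time $n$ on, seen in this frame, are again i.i.d. and independent of $\mathcal F_n$. In this subsection $L$, $\ell$ and $B_k$ refer to these kicks, preceded by the co-moving ones. This does not affect $u_n$, $R_n$ or the means $\beta_k$.

Let $\mathcal M(v,\varepsilon)$ be the mean velocity at time $n+N$ of the solution that equals $v$ just before kick $n$. Then $\beta_{n+N}=D\mathcal M(w_n,\varepsilon)y_n$. Using (3.3) and (3.5), we expand at $(u_n,0)$:
$$\beta_{n+N}=D\mathcal M\,y_n+D^2\mathcal M[w_n-u_n,R_n\beta_n]+\varepsilon\,\partial_\varepsilon D\mathcal M\,R_n\beta_n+O_N(\varepsilon^2)|\beta_n| .\tag{3.10}$$
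For every $b$ we have
$$D\mathcal M(u_n^b,0)=mL^b_{n+N,n},\qquad\partial_\varepsilon\mathcal M(u_n^b,0)=\sum_{k=n}^{n+N-1}mL^b_{n+N,k}\,g_k .$$
Differentiating these identities in $b$ gives the two second derivatives in (3.10).

Lemma 4 now bounds the terms of (3.10) uniformly in $N$. The first is $\beta_n+O(\varepsilon|\beta_n|)$. The second is $O(\varepsilon|\beta_n|)$. The third is $\varepsilon\sum_kB_k\beta_n+O(\varepsilon|\beta_n|)$. With (3.9) we obtain
$$\Delta\xi:=\xi_{n+N}-\xi_n=\varepsilon\sum_{k=n}^{n+N-1}B_k\xi_n+O(\varepsilon|\xi_n|),\tag{3.11}$$
where the constant does not depend on $N$.

Given $\mathcal F_n$, the matrices $B_k$ are uncorrelated, because the $g_k$ are centered and independent of each other and of the potential kicks. By the last assertion of Lemma 4, the conditional covariance of $B_k$ differs from the covariance of $B$ by $O(\theta^{k-n})$. Writing $\xi=\xi_n$, we conclude that
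$$\mathbb E[\Delta\xi\mid\mathcal F_n]=0,\qquad\mathbb E[\Delta\xi\otimes\Delta\xi\mid\mathcal F_n]=\varepsilon^2\Big(N\,\mathbb E_B[B\xi\otimes B\xi]+O(\sqrt N)|\xi|^2\Big).\tag{3.12}$$

### 3.5 Proof of Proposition 6

The generator of the process $M_t\xi$ is $\mathcal GH(\xi)=\frac12\mathbb E_B\,D^2H(\xi)[B\xi,B\xi]$. For fixed $t$, let
$$H(\xi)=\frac1t\int_0^t\mathbb E\log|M_s\xi|\,ds,\qquad\text{so that}\qquad\mathcal GH(\xi)=\frac1t\,\mathbb E\log\frac{|M_t\xi|}{|\xi|}.$$
The matrices $M_s^{\pm1}$ have moments of all orders. Hence $H-\log|\xi|$ is smooth away from $0$, and it is homogeneous of degree zero. Taylor's formula and (3.12) give
$$\mathbb E[H(\xi_{n+N})-H(\xi_n)\mid\mathcal F_n]=N\varepsilon^2\Big(\mathcal GH(\xi_n)+O(N^{-1/2})+O_N(\varepsilon)\Big).\tag{3.13}$$
The increments of $H(\xi_n)$ are bounded, so the strong law for martingale differences applies.

Choose $t$ such that $\min\mathcal GH$ is close to $\Lambda_-$, then $N$ large, then $\varepsilon$ small. This proves the lower bound. Choosing $t$ such that $\max\mathcal GH$ is close to $\Lambda_+$ proves the upper bound.

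Finally, suppose that $\Lambda_->0$. Let $y_n$ now be the finite difference between the solutions issued from $v_0+\beta$ and $v_0$, in the co-moving frame of the latter. As long as $\|y_n\|\le\varepsilon^3$, it satisfies (3.2) with $K_n$ changed by $O(\varepsilon^3)$. The cone estimate (3.5) therefore remains valid.

Over one block, $y$ then differs from its linearized evolution by a relative error $O_N(\varepsilon^3)$, so (3.13) also remains valid. On the event that $\|y_n\|\le\varepsilon^3$ for all $n$, we would thus have $H(\xi_n)\to+\infty$ almost surely. This event must have probability zero. $\square$

## 4 Shear flows in the space of mean velocities

We now prove Theorem 1 by checking the hypotheses of Lemma 5.

### 4.1 The one-dimensional polymer

Consider homogeneous i.i.d. potentials $F_n$ on the circle, and put $\mu=1/(2\nu)$. Lemma 3 and its time reversal provide positive solutions, unique up to normalization, of
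$$Z^-_{n+1}(x)\propto\int p(x-y-b)\,e^{\mu F_n(y)}Z_n^-(y)\,dy,\qquad Z^+_{n-1}(y)\propto\int p(x-y-b)\,e^{\mu F_n(x)}Z_n^+(x)\,dx .$$
The function $Z_n^-$ depends on the kicks before $n$, and $Z_n^+$ on the kicks after $n$. The probability measure
$$\pi_n^b(dx)\propto Z_n^-\,e^{\mu F_n}Z_n^+\,dx$$
is the law at time $n$ of a two-sided directed polymer.

Let $Z$ be the Hopf–Cole transform of $u^b$, and let $\phi$ solve (2.2) with drift $u^b$. Then $Z$ and $Z\phi$ solve the same linear equation, and $Z^+$ solves its adjoint. Hence $\int\phi\,d\pi_n^b$ is conserved, and $\phi$ converges to this constant.

The function $\rho^-=\partial_bu_0^b=1-2\nu\,\partial_b\partial_x\log Z_0^-$ is a probability density. Indeed, it is the limit of the evolutions of the constant $1$ under $\partial_t\rho+\partial_x(u\rho)=\nu\partial_x^2\rho$. By time reversal, $\rho^+=1+2\nu\,\partial_b\partial_x\log Z_0^+$ is also a probability density.

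Write $\langle\cdot\rangle$ and $\operatorname{Cov}$ for averages under $\pi_0^b$, and let $h=2\nu\,\partial_b\log(Z_0^-Z_0^+)$. Then
$$\partial_b\langle\phi\rangle=\mu\operatorname{Cov}(\phi,h),\qquad h'=\rho^+-\rho^-,\qquad\int|h'|\le2 .\tag{4.1}$$
Define
$$s(k)=\mathbb E\,\big|\partial_b\langle e^{2\pi ikx}\rangle\big|^2 .$$
By Galilean invariance, $s(k)$ does not depend on $b$.

**Lemma 7.** *If $F_0$ is not almost surely constant, then $s(k)>0$ for some $k\ge1$. If moreover $F_0=A\cos2\pi(x+\vartheta)$, then $s(1)>0$.*

*Proof.* Take $b=0$, and suppose that $h$ is almost surely constant. Then $\rho^-=\rho^+$. These two functions are independent, so they are non-random, and by homogeneity they equal $1$. Thus $R_n=1$ for all $n$, and (2.1) gives $u_n=0$ for all $n$. It follows that $p*e^{\mu F_0}$ is constant, and hence so is $F_0$. This contradicts the hypothesis.

So $h$ is non-constant with positive probability, and the first claim follows from (4.1).

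For a sinusoid with $A\neq0$, the phase $\vartheta$ is uniform and independent of $A$ and $Z_0^\pm$. If $s(1)=0$, then $\partial_\vartheta\langle h\rangle=\mu\operatorname{Cov}(h,\partial_\vartheta F_0)=0$, so $\langle h\rangle$ does not depend on $\vartheta$. This means that the convolution of $(h-\langle h\rangle)Z_0^-Z_0^+$ with $e^{\mu A\cos2\pi x}$ vanishes. The Fourier coefficients of the latter function are the Bessel values $I_k(\mu A)\ne0$. Hence $h$ is constant on the event $A\ne0$. This event is independent of $h$, which gives a contradiction. $\square$

### 4.2 Separable forcing

If $F_n=\sum_jF_{n,j}(x_j)$, the $j$th component $u_j$ of $u^b$ is the one-dimensional solution in the variable $x_j$, with mean $b_j$. The linearized equation decouples:
$$\partial_ty_i+\partial_i(u_iy_i)+\sum_{j\ne i}u_j\partial_jy_i=\nu\nabla^2y_i .$$
Its propagator is the tensor product of a Fokker–Planck propagator in $x_i$ and of propagators of type (2.2) in the other variables. Each factor converges exponentially to an operator of rank one. Thus $y_i$ approaches $(\ell_0^by)_i\,\partial_{b_i}u_i$, where
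$$(\ell_0^by)_i=\int y_i(x)\;dx_i\prod_{j\ne i}\pi_{0,j}^{b_j}(dx_j).\tag{4.2}$$
The limiting field is curl-free, so (V) holds.

By (4.2), $B=\sum_kB^k$, where
$$B^k_{ij}=\mathbf 1_{\{k_i=0\}}\;\hat g_{0,i}(k)\;\partial_{b_j}\prod_{l=1}^d\int e^{2\pi ik_lx}\,\pi_{0,l}^{b_l}(dx)\Big|_{b=0}.\tag{4.3}$$
This entry vanishes unless $k_i=0$ and $k_j\ne0$. Hence $B$ has zero diagonal and $B^kB^{-k}=0$. By homogeneity of $g$, the matrices $B^k$ and $B^{k'}$ are uncorrelated unless $k'=-k$. Therefore $\mathbb EB^2=0$.

Let $s_j$ be the function $s$ for the $j$th coordinate. For a real matrix $Y$, we keep only the wavevectors $k_je_j$, with any $k_j\ge1$, and obtain
$$\mathbb E\Big(\sum_{i,j}Y_{ij}B_{ij}\Big)^2\ge\sum_js_j(k_j)\;\mathbb E\Big|\sum_{i\ne j}Y_{ij}\,\hat g_{0,i}(k_je_j)\Big|^2 .\tag{4.4}$$
Choose $k_j$ by Lemma 7, with $k_j=1$ in case (a). Transversality then shows that the support of $B$ spans all matrices with zero diagonal. These generate $\mathfrak{sl}_d$.

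Lemma 5 and Proposition 6 now prove (a) and (b). Case (c) follows from the continuity of $B$ in $\alpha$ and the lower semicontinuity of $\Lambda_-$.

### 4.3 Weak forcing

Let $F_n=\alpha G_n$. At $\alpha=0$, condition (V) holds, $\ell_0^b=m$ and $B=0$. Integration by parts in the linearized equation gives
$$\frac d{dt}\,my=\int\big(y\,\nabla\!\cdot u+u\,\nabla\!\cdot y\big)\,dx .$$
To first order in $\alpha$, the right-hand side is computed by evolving $y$ and $u-b$ with $\partial_t+b\cdot\nabla=\nu\nabla^2$. Let $\hat g^\perp(k)$ be the part of $\hat g_0(k)$ orthogonal to $k$. Integrating over $t>0$, we find
$$\partial_\alpha(\ell_0^bg_0)\big|_{\alpha=0}=\frac1{2\nu}\sum_{k\ne0}\hat g^\perp(-k)\sum_{n\in\mathbb Z}\hat G_n(k)\,e^{-4\pi^2\nu|k|^2|n|+2\pi i\,n\,k\cdot b}.$$
Hence $B=\alpha B'+O(\alpha^2)$, with
$$B'=\sum_{k\neq0}c_k\;\hat g^\perp(-k)\otimes k .$$
The scalars $c_k$ are independent of $g_0$, and $\mathbb E|c_k|^2>0$ whenever $\mathbb E|\hat G_0(k)|^2>0$.

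As before, $\operatorname{tr}B'=0$ and $\mathbb E B'^2=0$. The argument of (4.4) shows that the span of the support of $B'$ contains $a\otimes k$ for all $a\perp k$, with $k$ running over a basis of $\mathbb R^d$. In the dual basis these matrices span all matrices with zero diagonal. Lemma 5 therefore applies to $B'$. By scaling and lower semicontinuity, $\Lambda_->0$ for small $\alpha\ne0$.

This proves (d) and completes the proof of Theorem 1. $\square$

### 4.4 The constant in two dimensions

For $d=2$ and separable forcing, the entries $B_{12}$ and $B_{21}$ are uncorrelated. Let $\sigma_1^2$ and $\sigma_2^2$ be their variances. Rescaling one coordinate, and rescaling time by $\sigma_1\sigma_2$, leads to $d\xi_1=\xi_2\,dW$ and $d\xi_2=\xi_1\,dW'$.

The ratio $r=\xi_1/\xi_2$ has generator $\frac12(1+r^4)\partial_r^2+r^3\partial_r$. Its stationary density is proportional to $(1+r^4)^{-1/2}$. The drift of $\frac14\log(\xi_1^4+\xi_2^4)$ is $r^2/(1+r^4)$. Averaging gives
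$$\Lambda=\frac{2\,\Gamma(3/4)^2}{\Gamma(1/4)^2}\,\sigma_1\sigma_2\approx0.228\,\sigma_1\sigma_2 .\tag{4.5}$$
Exponents of such $2\times2$ equations were computed in greater generality in [18,19].

## 5 The limit of small viscosity

We now prove Theorem 2. In this section constants do not depend on $\nu$.

It suffices to show that, in one dimension,
$$s(k)\le C\mu k^2,\qquad s(1)\ge c\mu\quad\text{for large }\mu.\tag{5.1}$$
Indeed, by (4.3), (4.4) and the $C^1$ bound on $g$, the covariance of $B/\sqrt\mu$ then lies between two positive multiples of the identity on matrices with zero diagonal. Such covariances with $\mathbb EB^2=0$ form a compact set. By Lemma 5 and semicontinuity, $\Lambda$ is positive and continuous on that set.

The idea behind (5.1) is as follows. The polymer is usually localized near one point, but a topological constraint forces it to jump as $b$ varies. These jumps occupy a fraction $O(\nu)$ of the values of $b$.

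Put $\chi(x)=e^{2\pi ix}$ and
$$z_n(b)=\int\chi\,d\pi_n^b,\qquad V_n=1-|z_n|^2 .$$
Thus $V_n$ is the variance of $\chi$. Each $z_n$ is $1$-periodic in $b$, and the sequence $(z_n)$ is stationary in $n$. By Galilean invariance, the joint law of $V_0$ and $\partial_bz_0$ does not depend on $b$.

### 5.1 Localization

Write $F_0=a_1\cos2\pi x+a_2\sin2\pi x$, where $a=(a_1,a_2)$ has a compactly supported $C^1$ density. As in [6], we exploit the randomness of this single kick.

Let $\phi$ be independent of $a$, and let $\sigma$ be a sinusoid of period one and unit amplitude. Then $\mu\operatorname{Cov}(\phi,\sigma)$ is a directional derivative of $\langle\phi\rangle$ with respect to $a$. Integration by parts gives
$$\big|\mathbb E_a\operatorname{Cov}(\phi,\sigma)\big|\le C\|\phi\|_\infty/\mu .\tag{5.2}$$
Taking $\phi=\sigma=\cos2\pi x$, and then $\phi=\sigma=\sin 2\pi x$, we get
$$\mathbb E_aV_0\le C/\mu .\tag{5.3}$$
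The variance of $\chi^k$ is at most $k^2V_0$, and the oscillation of $h$ is at most $1$. By (4.1), $s(k)\le\mu^2k^2\,\mathbb EV_0$. This is the upper bound in (5.1).

### 5.2 Bounded variation in the mean velocity

We claim that
$$\mathbb E\,|\partial_bz_0|\le C.\tag{5.4}$$
Let $x,\tilde x$ be independent samples of $\pi_0^b$, and write $[\phi]=\phi(x)-\phi(\tilde x)$. For $q\in\mathbb T$, let
$$\psi_q(x)=\tfrac12-\{x-q\},\qquad\sigma_q(x)=\sin2\pi(x-q),$$
where $\{\cdot\}$ is the fractional part. Then $[h]=\int[\psi_q]\,h'(q)\,dq$. Moreover,
$$|[\chi]|\,|[\psi_q]|\le2\,[\psi_q][\sigma_q]+6\,|[\chi]|^2 .\tag{5.5}$$
To check (5.5), suppose first that $x$ and $\tilde x$ are at distance less than $1/8$ and that $q$ lies between them. Then $[\psi_q]$ and $[\sigma_q]$ have the same sign, and $|[\chi]|\le2|[\sigma_q]|$. In all other cases $|[\psi_q]|\le2|[\chi]|$, while $|[\sigma_q]|\le|[\chi]|$ always holds.

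Average (5.5) over $x$, $\tilde x$ and $a$. By (5.2) and (5.3), the result is at most $C/\mu$ for every $q$. Since $h$ does not depend on $a$, (4.1) gives
$$\mathbb E_a|\partial_bz_0|\le\frac\mu2\int|h'(q)|\;\mathbb E_a\big\langle|[\chi]|\,|[\psi_q]|\big\rangle\,dq\le C,$$
which proves (5.4).

### 5.3 A constraint on winding numbers

Let $\mathcal E_n$ be the event that $V_n(b)\le\kappa$ for all $b$. For $\kappa<1$, the loop $b\mapsto z_n(b)$ avoids the origin on this event, so it has a winding number $\deg z_n$.

**Lemma 8.** *There is $\kappa\in(0,1)$ such that, for all large $\mu$, we have $\deg z_{n+1}=\deg z_n+1$ on $\mathcal E_n\cap\mathcal E_{n+1}$.*

*Proof.* Take $n=0$. Sample $x_0$ from $\pi_0^b$. Then sample a step $\Delta\in\mathbb R$ with density proportional to $e^{-\mu U(\Delta)}$, where
$$U(\Delta)=\tfrac12\Delta^2-\big(F_1+2\nu\log Z_1^+\big)(x_0+b+\Delta).$$
By the recursions for $Z^\pm$, the point $x_1=x_0+b+\Delta$ has law $\pi_1^b$ on the circle.

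The function $Z_1^+$ is a mixture of Gaussians of variance $2\nu$, so $(2\nu\log Z_1^+)''\ge-1$. Hence $U''\le Q$, where $Q=2+\sup|F_1''|$ and the supremum includes all realizations. Periodicity gives $U(\Delta-1)=U(\Delta)+\frac12-\Delta$. With $r=1/(2Q)$ it follows that
$$2\min U\le U(\Delta+r-1)+U(\Delta-r)\le2U(\Delta)-\big(\Delta-\tfrac12+\tfrac r2\big).$$
A symmetric inequality holds for negative $\Delta$. Also, $\int e^{-\mu(U-\min U)}\ge\sqrt{2\pi/(\mu Q)}$. The probability that $|\Delta|\ge\frac12-\frac r4$ is therefore at most $Ce^{-\mu r/8}$.

Consequently there is $\kappa>0$ such that, for large $\mu$, every $b$ and every realization, the average of $\cos2\pi\Delta$ is at least $-1+3\kappa$.

Now $e^{2\pi i\Delta}=\chi(x_1)\overline{\chi(x_0)}\,e^{-2\pi ib}$. Its average differs from
$$\zeta(b)=z_1\bar z_0\,e^{-2\pi ib}$$
by at most $\sqrt{V_0V_1}$. On $\mathcal E_0\cap\mathcal E_1$ we thus have $\operatorname{Re}\zeta\ge-1+2\kappa$ and $|\zeta|\ge1-\kappa$. The loop $\zeta$ avoids the negative real axis, so its winding number $\deg z_1-\deg z_0-1$ is zero. $\square$

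### 5.4 The lower bound

By (5.4), $\mathbb E\big[|\deg z_n|\,\mathbf 1_{\mathcal E_n}\big]\le C_1$. If $\mathcal E_0,\dots,\mathcal E_N$ all occur, Lemma 8 gives $|\deg z_0|+|\deg z_N|\ge N$. For a fixed $N\ge4C_1$, they therefore all occur with probability at most $1/2$. By stationarity,
$$\mathbb P(\mathcal E_0^{\,c})\ge\frac1{2(N+1)} .$$
On the other hand, (5.3) shows that $V_0(0)<\kappa/2$ with probability $1-O(1/\mu)$.

Hence, with probability bounded away from zero, $V_0$ climbs from $\kappa/2$ to $\kappa$ as $b$ runs over $[0,1]$. Since $|\partial_bV_0|\le2|\partial_bz_0|$, the Cauchy–Schwarz inequality gives
$$c\le\mathbb E\int_0^1|\partial_bz_0|\,\mathbf 1_{\{V_0\ge\kappa/2\}}\,db\le\Big(s(1)\;\mathbb P(V_0\ge\kappa/2)\Big)^{1/2}\le C\Big(\frac{s(1)}\mu\Big)^{1/2}.$$
This is the lower bound in (5.1), and Theorem 2 follows. $\square$

## 6 Concluding remarks and open questions

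The synchronization described in [1] depends on the force being exactly a gradient. For large-scale forcing it is lost, at every Reynolds number, under arbitrarily small solenoidal perturbations. The resulting sensitivity, measured by $\Lambda$, is proportional to the Reynolds number.

The results are perturbative in $\varepsilon$, and the threshold $\varepsilon_0$ depends on $\nu$. Theorem 2 thus concerns the limit $\varepsilon\to0$ followed by $\nu\to0$. We do not know the behavior of the exponent when $\nu\to0$ at fixed $\varepsilon$. The divergence of $\Lambda$ suggests that solutions might separate in finite time in that limit, but nothing here proves it.

In two dimensions, Proposition 6 applies to every potential forcing satisfying the assumptions of Section 1.1. The sign of $\Lambda_\pm$ for strong forcing far from the separable class remains open. For $d\ge3$ it is also open whether (V) can fail, that is, whether potential Burgers turbulence can amplify vorticity.

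Finally, the boundedness of the kicks is used to keep the solution close to the potential régime at all times. Treating Gaussian white noise would require control of rare large excursions.
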